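# A positive mass theorem for the curl operator and the curl–Yamabe problem in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the curl–Yamabe problem for every metric on every closed oriented 3-manifold whose triple cup product vanishes, in particular on all rational homology spheres. The main step is a positive mass theorem that needs no curvature assumption. We also solve the analogous problem for the critical Maxwell equation on all closed oriented 4-manifolds, except the locally conformally flat ones with $b_2>0$.

## 1. Introduction

Throughout, $(M,g)$ is a closed, connected, oriented, smooth Riemannian manifold of dimension $n\in\{3,4\}$. We call it *round* if it is conformally diffeomorphic to the standard sphere. We study three conformal invariants:

$$
Y(M)=\inf_{\int\alpha\wedge d\alpha>0}\frac{\|d\alpha\|_{3/2}^2}{\int_M\alpha\wedge d\alpha}\quad(n=3),\qquad
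K(M)=\sup_{d\alpha\ne0}\ \min_{d\gamma=0}\frac{\|\alpha+\gamma\|_n}{\|d\alpha\|_{n/2}},
$$

$$
\mu^c(M)=\inf_{\tilde g\in[g]}\mu_1(\tilde g)\operatorname{Vol}(\tilde g)^{2/n}.
$$

Here $\alpha,\gamma$ are 1-forms, and $\mu_1$ is the first eigenvalue of the Hodge Laplacian on coexact 1-forms. After a choice of gauge and a rescaling, extremals for $Y$ and $K$ are weak solutions of, respectively,

$$
\operatorname{curl}\alpha=2|\alpha|\alpha, \tag{1}
$$

$$
d^*\big(|d\alpha|^{n/2-2}d\alpha\big)=|\alpha|^{n-2}\alpha . \tag{2}
$$

For $n=4$, equation (2) is the critical Maxwell equation $d^*d\alpha=|\alpha|^2\alpha$.

### Previous results

Wang and Zhang proved that $Y(S^3)=2(2\pi^2)^{1/3}$ [WZ2]. In [WZ3] they posed the *curl–Yamabe problem*: does (1), or its analogue in dimension $4k+3$, have a nontrivial solution on every closed oriented manifold?

They proved that $Y(M)$ is at most the constant of the sphere. They also proved that strict inequality yields a minimizer in $C^{0,\tau}\cap W^{1,2}$ which is smooth off its zero set. They established strict inequality in dimensions $n\ge7$ for manifolds that are not locally conformally flat. That argument uses the Weyl tensor and leaves dimension three open. Earlier, Enciso, Gerner and Peralta-Salas [EGP] had proved local optimality of the round metrics on $S^3$ and $\mathbb{RP}^3$.

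Jammes [J] proved the non-strict inequality $0<\mu^c(M)\le\mu^c(S^n)$ and raised the question of extremals. Frank and Loss [FL] proved that $K(S^3)$ is attained. The value of $K(S^3)$ is still unknown [M].

### New results

Consider the topological condition

**(T)** either $n=3$ and $a\cup b\cup c=0$ for all $a,b,c\in H^1(M;\mathbb R)$, or $n=4$ and $b_2(M)=0$.

For $n=3$, (T) says that $M$ has no map of nonzero degree to the 3-torus. It holds whenever $b_1(M)\le2$, and it is preserved by connected sums.

**Theorem 1.** *Let $n=3$ and assume (T). If $(M,g)$ is not round, then*
$$Y(M)<Y(S^3).$$
*Consequently, for every metric on $M$, the infimum $Y(M)$ is attained and (1) has a nontrivial solution.*

**Theorem 2.** *Assume either (T), or that $n=4$ and $g$ is not locally conformally flat. Then $K(M)$ is attained, and (2) has a nontrivial weak solution of least action. If $(M,g)$ is not round, then*
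$$K(M)>K(S^n)\qquad\text{and}\qquad \mu^c(M)<\mu^c(S^n).$$

In dimension four this covers, for example, every metric on a manifold that is simply connected or has nonzero signature.

I do not settle the problem for every metric on a 3-manifold with nonzero triple cup product. The cup product enters the mass formula (12) below as an additional term. For those manifolds I prove only the following.

**Proposition 3.** *Let $n=3$ and suppose that (T) fails. Then $Y<Y(S^3)$, and hence (1) is solvable,*

*(a) for a $C^0$-open and $C^2$-dense set of smooth metrics on $M$;*

*(b) for every metric, after passing to a suitable finite cyclic cover.*

The locally conformally flat cases with $n=4$, $b_2>0$, and with $n\ge7$, are not treated.

### Method

Bartsch and Mederski [BM] handle the infinite-dimensional kernel of curl by keeping it as a variable and eliminating it through a convex minimization. This is how the minimum in the definition of $K$ arises; see also [MS].

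We apply that minimization on the conformal blow-up $M\setminus\{P\}$, the space used by Schoen for the Yamabe problem (see [LP]). By duality, the minimum over the kernel measures the energy that a concentrating test form can save. We then take the wedge product of the minimizers belonging to an orthonormal frame. Hadamard's inequality gives the sign of the resulting mass. This use of a null Lagrangian is modelled on the translation method of Murat–Tartar and Lurie–Cherkaev for composites.

Averaging over rotations removes all first-order terms, so no formula for the extremals on the sphere is needed.

## 2. Extremals

For an $l$-form $\eta$ put
$$I(\eta)=\int|\eta|^{n/l}\,dv,\qquad \|\eta\|=I(\eta)^{l/n}.$$
Both are conformally invariant. For $2\le l\le n-1$, let $\mathcal B^l$ be the space of exact $l$-forms in $L^{n/l}$.

We use the following facts from $L^p$ Hodge theory [S]. The space $\mathcal B^l$ is closed. There is a bounded linear choice of primitive $\mathcal B^l\to W^{1,n/l}\subset L^{n/(l-1)}$. Exact and closed forms of complementary degrees and dual exponents are each other's annihilators under the wedge pairing.

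For $\beta=d\alpha\in\mathcal B^2$ and $\omega=d\alpha'\in\mathcal B^{n-1}$ define
$$\mathcal H(\beta,\omega)=\int\alpha\wedge\omega=\int\alpha'\wedge\beta .$$
The Hahn–Banach theorem gives
$$
K(M)=\sup\frac{\mathcal H(\beta,\omega)}{\|\beta\|\,\|\omega\|}. \tag{3}
$$
For $n=3$, the same supremum restricted to $\omega=\beta$ is $1/Y(M)$. **We write $\Lambda$ for either $K$ or $1/Y$.** In the second case all pairs are understood to satisfy $\omega=\beta$.

The next lemma is a standard application of Lions' method [L]. For $Y$ it is contained in [WZ2, WZ3], and for $K(S^3)$ in [FL].

**Lemma 4.** *$\Lambda(M)$ is attained if $\Lambda(M)>\Lambda(S^n)$, and also if $M=S^n$.*

*Proof.* Take a maximizing sequence $(\beta_j,\omega_j)$ with unit norms. If $M=S^n$, use Hersch's lemma to apply conformal maps so that $|\beta_j|^{n/2}dv$ has centre of mass zero.

Pass to weak limits $\beta,\omega$. Write $\beta_j-\beta=d\xi_j$ and $\omega_j-\omega=d\zeta_j$, where $\xi_j\rightharpoonup0$ in $W^{1,n/2}$ and $\zeta_j\rightharpoonup0$ in $W^{1,n/(n-1)}$. Along a subsequence, as measures,
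$$
|\beta_j|^{n/2}dv\rightharpoonup\mu,\qquad |\omega_j|^{n/(n-1)}dv\rightharpoonup\mu',\qquad \xi_j\wedge d\zeta_j\rightharpoonup\nu .
$$
Then $\Lambda(M)=\mathcal H(\beta,\omega)+\nu(M)$.

By Lions' lemma, any weak limit of $|\xi_j|^ndv$ is purely atomic. By Hölder's inequality, so is $\nu$. Apply the inequality of the sphere, in normal coordinates at a point $x$, to $d(\phi\xi_j)$ and $d(\phi\zeta_j)$, where $\phi$ is a cutoff. The terms containing $d\phi$ tend to zero by Rellich's theorem. Letting $j\to\infty$ and then shrinking the cutoff gives
$$\nu\{x\}\le\Lambda(S^n)\,\mu\{x\}^{2/n}\mu'\{x\}^{(n-1)/n}.$$

Set
$$w_0=\frac{2I(\beta)+(n-1)I(\omega)}{n+1},\qquad w_x=\frac{2\mu\{x\}+(n-1)\mu'\{x\}}{n+1}.$$
Lower semicontinuity gives $w_0+\sum w_x\le1$. The arithmetic–geometric mean inequality gives
$$\Lambda(M)\le\Lambda(M)\,w_0^{1+1/n}+\Lambda(S^n)\sum_x w_x^{1+1/n}.$$
So either $w_0=1$, or some $w_x=1$ and $\Lambda(M)=\Lambda(S^n)$. The second alternative is excluded by the strict inequality or by the centre of mass condition. Hence $w_0=1$ and $\nu(M)\le0$, so $(\beta,\omega)$ is extremal. ∎

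Let $(\beta,\omega)$ be extremal for $K$. Let $\alpha,\alpha'$ be their primitives of least norm. Equality in Hölder's inequality gives
$$
d\alpha'=c*|\alpha|^{n-2}\alpha,\qquad d\alpha=c'*|\alpha'|^{\frac n{n-2}-2}\alpha',\qquad c,c'>0. \tag{4}
$$
Thus a multiple of $\alpha$ solves (2).

If $\beta$ is extremal for $Y$, the Lagrange multiplier rule shows that a positive multiple $\alpha$ of $*|\beta|^{-1/2}\beta$ is a primitive of $\beta$. Then (4) holds with $\alpha'=\alpha$, and a multiple of $\alpha$ solves (1).

**Lemma 5.** *Extremal pairs on $S^n$ are continuous.*

*Proof.* We work in a stereographic chart, on small concentric balls $B_r$. All estimates are locally uniform in the centre.

Let $a$ be a 1-form with $\operatorname{div}(|a|^{n-2}a)=0$. Put $\psi(r)=\|a\|_{L^n(B_r)}$ and $\varphi(r)=\|da\|_{L^{n/2}(B_r)}$. By the Sobolev–Poincaré inequality for forms [IL], we can write $a=v+df_0$ on $B_r$ with $\|v\|_n\le C\varphi$.

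Let $f$ be the $n$-harmonic function with the boundary values of $f_0$. Test both equations with $f_0-f$ and use the monotonicity of $a\mapsto|a|^{n-2}a$. This gives
$$
\|df\|_{L^n(B_r)}\le C(\psi+\varphi),\qquad \|a-df\|_{L^n(B_r)}^n\le C(\psi+\varphi)^{n-1}\varphi. \tag{5}
$$
The interior $C^{1,\kappa}$ estimate for $n$-harmonic functions [U] states that
$$\sup_{B_{r/2}}|df|+r^\kappa[df]_{C^\kappa(B_{r/2})}\le Cr^{-1}\|df\|_{L^n(B_r)}.$$
By Young's inequality it follows that, for $0<t\le\frac12$,
$$\psi(tr)\le Ct\,\psi(r)+C_t\,\varphi(r).$$

By (4), this applies to $a=\alpha$. If $n=3$ it also applies to $\alpha'$, and we let $\psi,\varphi$ denote the sums over the two forms. In both dimensions we claim that
$$\varphi(tr)\le Ct^2\varphi(r)+C\psi(r)^2 .$$
For $n=3$ this is immediate from (4). For $n=4$, put $\beta_1=d\Delta^{-1}(1_{B_r}d^*\beta)$. The Hardy–Littlewood–Sobolev inequality gives $\|\beta_1\|_2\le C\psi^3$. Since $\beta-\beta_1$ is harmonic in $B_r$, the claim follows.

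Given $\tau\in(0,1)$, fix $t$ with $Ct\le t^\tau/2$. For small $r$ the function $\Psi=\psi+2C_tt^{-\tau}\varphi$ satisfies $\Psi(tr)\le t^\tau\Psi(r)$. Iteration gives $\psi\le Cr^\tau$, and then $\varphi\le Cr^{2\tau}$.

Take $\rho=r^{1+1/(2n)}$, and let $a_0$ be the value of $df$ at the centre. By (5),
$$
\rho^{-n}\int_{B_\rho}|a-a_0|^n\le Cr^{(n+1)\tau-n-1/2}+Cr^{\kappa/2-n(1-\tau)} .
$$
Both exponents are positive for $\tau$ near 1. By Campanato's criterion $a$ is Hölder continuous.

For $n=3$ the lemma now follows from (4). For $n=4$, (4) shows that $\omega$ is continuous and $d^*\beta$ is locally bounded. Since $d\beta=0$, elliptic regularity shows that $\beta$ is continuous. ∎

From now on, **$(\beta,\omega)$ is a fixed extremal pair on $S^n=\mathbb R^n\cup\{\infty\}$, with unit norms and $\omega(0)\ne0$.** The last condition is arranged by a rotation of the sphere.

## 3. The blow-up and the test forms

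### The blow-up

Fix $P\in M$. By [C, G], some conformal metric has normal coordinates $z$ at $P$ in which $\det g_{ij}=1$ near $P$. After scaling, this holds for $|z|\le2$. Then $\operatorname{Ric}(P)=0$, and
$$g_{ij}z^j=z^i,\qquad g_{ij}=\delta_{ij}-\tfrac13W_{ikjm}z^kz^m+O(|z|^3).$$
Here $W$ is the Weyl tensor at $P$. It is zero if $n=3$.

Put $y=z/|z|^2$ and $r=|y|$, and orient $z$ so that $y$ is positively oriented. On $X=M\setminus\{P\}$, multiply the metric by a positive function equal to $|z|^{-4}$ on the end $\{r\ge1\}$, and call the result $g$ again.

The Jacobian matrix of the inversion is a multiple of the reflection in $z^\perp$, which commutes with $(g_{ij})$. So in the coordinates $y$ on the end, $g=e^h$ for a symmetric matrix $h$ satisfying
$$
\operatorname{tr}h=0,\quad hy=0,\quad h=h_0+O(r^{-3}),\quad (h_0)_{ij}=-\tfrac13W_{ikjm}\frac{y^ky^m}{r^4}. \tag{6}
$$
In particular $dv_g=dy$ there.

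In Sections 3–6, pointwise norms without a subscript are Euclidean. Let $h\cdot$ denote the action of $h$ on forms as a derivation. It is symmetric, and $|\eta|_g^2=\langle e^{-h\cdot}\eta,\eta\rangle$. Since $\operatorname{tr}h=0$, it anticommutes with the Euclidean Hodge star. We have
$$
|\eta|_g^p=|\eta|^p-\tfrac p2|\eta|^{p-2}\langle h\cdot\eta,\eta\rangle+O(|h|^2|\eta|^p). \tag{7}
$$

Choose a smooth map $\Phi:X\to\mathbb R^n$ that equals $y$ on the end and maps the rest of $X$ into the unit ball. It extends to a smooth map $M\to S^n$ of degree one. Put $\Omega=\Phi^*dy$.

### Averaging

Let $\mathbb E$ denote the Haar mean over $R\in SO(n)$.

**Lemma 6.** *Let $\eta$ be a continuous form on $\mathbb R^n$ and let $p>1$. At every point $y$ of the end,*
$$\mathbb E\big[\,|R^*\eta|^{p-2}\langle h\cdot R^*\eta,R^*\eta\rangle\big]=0 .$$

*Proof.* The left side is a linear function of the matrix $h(y)$. It is invariant under conjugation by the stabilizer $SO(n-1)$ of $y$. The mean of these conjugates of $h(y)$ is zero, because $h(y)$ is a trace-free symmetric map of $y^\perp$. ∎

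### Test forms

Let $\eta$ be $\beta$ or $\omega$. Let $l$ be its degree, and put $p=n/l$ and $b=\eta(0)$. For small $\varepsilon>0$ define
$$\eta_R=\varepsilon^{-l}(\varepsilon R)^*\eta,\qquad b_R=R^*b .$$
The forms $\eta_R$ are uniformly bounded, and $\int_{\mathbb R^n}|\eta_R|^p=\varepsilon^{-n}$. As $\varepsilon\to0$, we have $\eta_R\to b_R$ locally uniformly, and uniformly in $R$.

Approximating $\beta,\omega$ uniformly by smooth exact forms, we see that $\Phi^*\eta_R$ is exact on $M$. Since $\deg\Phi=1$, we also get
$$
\mathcal H(\Phi^*\beta_R,\Phi^*\omega_R)=\varepsilon^{-n-1}\Lambda(S^n). \tag{8}
$$

Our test forms will be $\tilde\eta=\Phi^*\eta_R+d\xi_R$, where $\xi_R$ is smooth with compact support in $X$. Put
$$\rho_R=\varepsilon^{n+1}\mathcal H(\tilde\beta,\tilde\omega)/\Lambda(S^n).$$
Suppose that $\rho_R>0$ for all $R$. Take logarithms in the definition of $\Lambda(M)$, use $\log x\le x-1$, and average. This gives
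$$
\log\frac{\Lambda(M)}{\Lambda(S^n)}\ \ge\ \mathbb E\log\rho_R-\varepsilon^n\Big[\tfrac2n\big(\mathbb E I(\tilde\beta)-\varepsilon^{-n}\big)+\tfrac{n-1}n\big(\mathbb E I(\tilde\omega)-\varepsilon^{-n}\big)\Big]. \tag{9}
$$
Our task is to make the right side positive.

## 4. The positive mass theorem

In this section and the next, assume $W(P)=0$. Then $h=O(r^{-3})$, so $h\in L^2\cap L^\infty$.

Let $l\in\{2,n-1\}$, and put $k=n-l$, $p=n/l$ and $q=n/k$. The exponents $p\le2\le q$ are conjugate, and $q$ is an integer. For a constant $l$-form $b$ define
$$
e(b)=\int_X\Big(\mathbb E|\Phi^*b_R|_g^p\,dv_g-|b|^p\,\Omega\Big),
$$
$$
\Pi(b)=\inf_{\xi\in C_c^\infty}\int_X\big(|\Phi^*b+d\xi|_g^p-|\Phi^*b|_g^p\big)\,dv_g .
$$
The first integral converges absolutely, by (7) and Lemma 6. The function $\Pi$ is nonpositive and upper semicontinuous. We shall see that it is bounded on unit forms. Define the **mass**
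$$m(b)=-e(b)-\mathbb E\,\Pi(b_R).$$
It is homogeneous of degree $p$ in $b$.

**Theorem 7.** *Assume (T). Then $m(b)\ge0$. If $l=n-1$, $b\neq0$ and $m(b)=0$, then $M$ is round.*

We may assume $|b|=1$. Write $b=*a$ with $a$ a constant $k$-form. For a $k$-form $\theta$ and an $l$-form $\sigma$, Young's inequality gives
$$
D(\theta,\sigma):=\big(\tfrac1q|\theta|_g^q+\tfrac1p|\sigma|_g^p\big)dv_g-\theta\wedge\sigma\ \ge0,
$$
with equality when $\sigma=|\theta|_g^{q-2}*_g\theta$. Let $\mathcal Z$ be the space of closed $k$-forms in $L^2(X)\cap L^q(X)$.

### Step 1: minimization over the kernel

We claim that
$$
-\tfrac1p\Pi(b)=\min_{\gamma\in\mathcal Z}\int_XD(\Phi^*a+\gamma,\Phi^*b). \tag{10}
$$

Put $\sigma=\Phi^*b$. On the Banach space $V=L^2+L^p$ of $l$-forms consider the convex functional
$$
G(\eta)=\int_X\Big[\tfrac1p\big(|\sigma+\eta|_g^p-|\sigma|_g^p\big)dv_g-\Phi^*a\wedge\eta\Big].
$$
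On the end, the integrand is bounded in absolute value by $C|h||\eta|+C\min(|\eta|^2,|\eta|^p)$. On the compact remainder it is bounded by $C(1+|\eta|_g^p)$. Thus $G$ is bounded on bounded sets, and hence continuous.

Let $\mathcal N=\{d\xi:\xi\in C_c^\infty\}$. By Stokes' theorem, $\inf_{\mathcal N}G=\Pi(b)/p$. The dual of $V$ is $L^2\cap L^q$, and the annihilator of $\mathcal N$ is $\mathcal Z$. For $\gamma\in\mathcal Z$ and $\theta=\Phi^*a+\gamma$,
$$
G(\eta)-\int_X\gamma\wedge\eta=\int_X\big[D(\theta,\sigma+\eta)-D(\theta,\sigma)\big]. \tag{11}
$$

Taking $\eta\in\mathcal N$ in (11) gives $\Pi(b)/p\ge-\int D(\theta,\sigma)$ for every $\gamma\in\mathcal Z$. For $\gamma=0$, the density $D$ on the end is a smooth nonnegative function of $h$ that vanishes at $h=0$. It is therefore $O(|h|^2)$. So $\Pi$ is bounded on unit forms.

Next, separate the open convex set $\{(\eta,t):t>G(\eta)\}$ from the affine subspace $\mathcal N\times\{\Pi(b)/p\}$. Since $G$ is finite everywhere, the separating hyperplane is a graph. We obtain $\gamma\in\mathcal Z$ such that the left side of (11) is at least $\Pi(b)/p$ for all $\eta\in V$.

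For a compact set $A\subset X$, choose $\eta=1_A\big(|\theta|_g^{q-2}*_g\theta-\sigma\big)\in L^p$. Then (11) gives $\Pi(b)/p\le-\int_AD(\theta,\sigma)$. Exhausting $X$ proves (10).

### Step 2: the wedge product of the minimizers

Choose unit $k$-forms $a_1,\dots,a_q$ as follows.

- If $k=1$, take $a_i=dy^i$.
- If $k=2$, so that $n=4$, take $a_1=a$ and $a_2=*a$.

All of them lie in the $SO(n)$-orbit of $a$. In the second case this is seen by writing $a=s\,e^{12}+t\,e^{34}$ and exchanging the two planes.

Put $b_i=*a_i$. Then $a_1\wedge\dots\wedge a_q=dy$, and replacing $a_i$ in this product by a $k$-form $c$ gives $c\wedge b_i$. Moreover $\sum_i\langle h\cdot b_i,b_i\rangle=0$ for every trace-free symmetric $h$. These properties are preserved by rotations.

Fix $R$. Put $\sigma_i=\Phi^*R^*b_i$ and $\theta_i=\Phi^*R^*a_i+\gamma_i$, where $\gamma_i$ is a minimizer in (10) for $R^*b_i$. Expand
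$$
\Theta:=\theta_1\wedge\dots\wedge\theta_q=\Omega+\sum_i\gamma_i\wedge\sigma_i+Z,
$$
where $Z$ collects the terms with at least two factors $\gamma_i$. By Hölder's inequality $Z$ is integrable.

Since $\theta_i\wedge\sigma_i=\Omega+\gamma_i\wedge\sigma_i$ and $q-1=q/p$, we have the pointwise identity
$$
\sum_iD(\theta_i,\sigma_i)-\frac1p\sum_i\big(|\sigma_i|_g^p\,dv_g-\Omega\big)=\Big(\frac1q\sum_i|\theta_i|_g^q\,dv_g-\Theta\Big)+Z .
$$
The second sum on the left is $O(|h|^2)$ on the end, by (7). Integrate, use (10), and average over $R$. This gives the mass formula
$$
\frac qp\,m(b)=\mathbb E\left[\int_X\Big(\frac1q\sum_i|\theta_i|_g^q\,dv_g-\Theta\Big)+\int_XZ\right]. \tag{12}
$$
The expression in square brackets is measurable in $R$, because by (10) the integral of the left side is.

The first integrand in (12) is nonnegative. For $k=1$ this follows from Hadamard's inequality and the arithmetic–geometric mean inequality. For $k=2$ it follows from the Cauchy–Schwarz inequality.

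### Step 3: under (T), $\int_XZ=0$

We first show that compactly supported forms are dense in $\mathcal Z$. The annulus $A_L=\{L<r<2L\}$ has no cohomology in degree $k$. So any $\gamma\in\mathcal Z$ can be written there as $d\zeta$, with
$$\|\zeta\|_{L^s(A_L)}\le CL\|\gamma\|_{L^s(A_L)},\qquad s=2,q.$$
For $k=1$ this is the Poincaré inequality for the primitive of mean zero. For $k=2$ we have $q=2$, and it follows from $L^2$ Hodge theory.

Replace $\gamma$ by $d(\chi\zeta)$ on $A_L$ and by zero beyond it, where $\chi$ falls from 1 to 0 across $A_L$ and $|d\chi|\le C/L$. The resulting closed forms converge to $\gamma$ in $L^2\cap L^q$ as $L\to\infty$. They can then be smoothed.

The integral $\int Z$ is continuous in $(\gamma_1,\dots,\gamma_q)\in\mathcal Z^q$. So we may assume that the $\gamma_i$ are smooth and compactly supported. Every term of $Z$ that contains an exact factor $\Phi^*R^*a_i$ then integrates to zero, by Stokes' theorem. The only other term is $\gamma_1\wedge\dots\wedge\gamma_q$. Its integral is a cup product on $M$, which vanishes by (T).

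This proves $m(b)\ge0$.

### Step 4: rigidity

Let $k=1$ and $m(b)=0$. For some $R$, the first integrand in (12) vanishes almost everywhere. Then the $\theta_i$ are $g$-orthogonal and of equal length, and $\Theta\ge0$, almost everywhere.

On any small ball write $\theta_i=dF_i$. The map $F\in W^{1,n}$ is a 1-quasiregular map from a smooth Riemannian manifold to $\mathbb R^n$. For $n\ge3$, such a map is either constant or a smooth local conformal diffeomorphism (Reshetnyak, Iwaniec; see [LS, §4]).

Since $\gamma_1\in L^n$, the integral of $|\theta_1|_g^n$ is infinite over every punctured neighbourhood of $P$. As $X$ is connected, the constant alternative never occurs. Thus $\hat g=\sum\theta_i^2$ is a smooth flat metric on $X$, conformal to $g$.

By continuity, the Cotton tensor (if $n=3$) or the Weyl tensor (if $n=4$) vanishes on all of $M$. So $P$ lies in a conformally flat coordinate ball $U$. The set $U\setminus\{P\}$ is simply connected, so $F$ is defined on all of it. By Liouville's theorem, $F$ is a Möbius map in this chart. The infinite volume forces $F(P)=\infty$.

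Hence $(X,\hat g)$ is complete and flat, and outside a compact set it is isometric to the exterior of a Euclidean ball. By the equality case of the Bishop–Gromov theorem it is isometric to $\mathbb R^n$. Near $P$ this isometry agrees with $F$ up to a rigid motion. It therefore extends to a conformal diffeomorphism $M\to S^n$. Theorem 7 is proved. ∎

## 5. The strict inequality when $W(P)=0$

**Proposition 8.** *Assume (T), $W(P)=0$, and that $M$ is not round. Then $\Lambda(M)>\Lambda(S^n)$.*

*Proof.* Let $\eta$ be $\beta$ or $\omega$, and let $b=\eta(0)$. Since $\deg\Phi=1$,
$$
\mathbb E I(\Phi^*\eta_R)-\varepsilon^{-n}=\int_X\mathbb E\Big[|\Phi^*\eta_R|_g^p\,dv_g-\big(|\eta_R|^p\circ\Phi\big)\,\Omega\Big].
$$
By (7) and Lemma 6, the integrand is $O(|h|^2)$ on the end, uniformly in $\varepsilon$. Dominated convergence gives
$$
\mathbb E I(\Phi^*\eta_R)-\varepsilon^{-n}\longrightarrow e(b). \tag{13}
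$$

Fix $\delta>0$. The infimum defining $\Pi$ may be taken over a fixed sequence $\xi^1,\xi^2,\dots$ of test forms, independent of $b$. For each $R$, let $\xi_R$ be the first of $\xi^1,\dots,\xi^N$ that gives the least value for $b_R$. By monotone convergence we can fix $N$ so large that the mean of these values is at most $\mathbb E\,\Pi(b_R)+\delta$.

The map $R\mapsto\xi_R$ is measurable and takes finitely many values. Put $\tilde\eta=\Phi^*\eta_R+d\xi_R$. Since $\eta_R\to b_R$ locally uniformly, (13) gives
$$\limsup_{\varepsilon\to0}\big(\mathbb E I(\tilde\eta)-\varepsilon^{-n}\big)\le-m(b)+\delta .$$
When $\Lambda=1/Y$, we use the same correction for $\beta$ and $\omega$.

The corrections change the pairing (8) by $O(1)$. So $\rho_R=1+O(\varepsilon^{n+1})$ uniformly in $R$. Now (9) gives
$$
\log\frac{\Lambda(M)}{\Lambda(S^n)}\ge\varepsilon^n\Big[\tfrac2n\,m(\beta(0))+\tfrac{n-1}n\,m(\omega(0))-2\delta-o(1)\Big].
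$$
By Theorem 7, $m(\beta(0))\ge0$ and $m(\omega(0))>0$. Choose $\delta$ small, and then $\varepsilon$ small. ∎

## 6. The strict inequality when $W(P)\ne0$

**Proposition 9.** *If $n=4$ and $W(P)\ne0$, then $K(M)>K(S^4)$. No topological assumption is needed.*

*Proof.* **The corrections.** The symmetries of $W$ give $\partial_i(h_0)_{ij}=0$ and $h_0y=0$. For a constant $l$-form $b$ put $u_b=h_0\cdot b$, and define
$$
v_b=u_b\quad(l=3),\qquad v_b=u_b-dr\wedge\iota_{\partial_r}u_b\quad(l=2).
$$
We claim that $v_b=d\xi_b$ on $\mathbb R^4\setminus\{0\}$, where the coefficients of $\xi_b$ are homogeneous of degree $-1$, and $\xi_b$ depends bilinearly and $SO(4)$-equivariantly on $(W,b)$.

For $l=3$, write $b=*a$. Then $u_b=-*(h_0a)$ is closed. It is homogeneous of weight one under dilations, so Cartan's formula allows us to take $\xi_b=\iota_yu_b$.

For $l=2$, the form $v_b$ is the radial pullback of the restriction of $u_b$ to $S^3$. Put $c=*b$, so that $*u_b=-h_0\cdot c$. Then
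$$
y^j\partial_i\big((h_0)_{ik}c_{kj}+c_{ik}(h_0)_{kj}\big)=-c_{ik}(h_0)_{ki}=0 .
$$
This says that $dr\wedge du_b=0$. So the restriction of $u_b$ to $S^3$ is closed, and hence exact. Let $\xi_b$ be the radial pullback of its coexact primitive. This proves the claim.

In both cases $\langle u_b,v_b\rangle=|v_b|^2$. Moreover, at every point,
$$
\mathbb E\Big[\tfrac12|u_{b_R}|^2-|v_{b_R}|^2\Big]=
\begin{cases}0,&l=2,\\[2pt] -\tfrac18|h_0|^2|b|^2,&l=3.\end{cases} \tag{14}
$$
For $l=3$ this follows from $\mathbb E|h_0R^*a|^2=\frac14|h_0|^2|a|^2$. For $l=2$ we use that $u_{*b}=-*u_b$, that $*$ exchanges tangential and normal parts, and that $*b$ lies in the orbit of $b$.

**The test forms.** Fix $\delta\in(0,1)$ so small that $|\omega|\ge|\omega(0)|/2$ on $B_{2\delta}$. Let $\chi$ be a radial cutoff supported in $\{2\le r\le2\delta/\varepsilon\}$, equal to 1 on $\{4\le r\le\delta/\varepsilon\}$, with $|d\chi|\le C/r$. For $\eta\in\{\beta,\omega\}$ and $b=\eta(0)$ put
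$$\tilde\eta=\Phi^*\eta_R+V,\qquad V=d(\chi\,\xi_{b_R})=O(r^{-2}).$$

We shall use the following fact.

$(\ast)$ Every $SO(4)$-invariant linear functional on the space of algebraic Weyl tensors is zero.

Indeed, that space is the sum of two nontrivial irreducible representations. Below, $o_\delta(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in $\varepsilon$ and $R$.

**The energies.** The compact part of $X$ contributes $O(1)$ to $\mathbb E I(\tilde\eta)-\varepsilon^{-4}$. By (7) and Lemma 6, the region $r\ge2\delta/\varepsilon$ contributes at most $C(\varepsilon/\delta)^4\varepsilon^{-4}=O_\delta(1)$.

On $1\le r\le2\delta/\varepsilon$ the weight $|\eta_R|^{p-2}$ is bounded; it equals 1 if $l=2$. Expand $\langle e^{-h\cdot}\tilde\eta,\tilde\eta\rangle$ and use the concavity of $t\mapsto t^{p/2}$. We get
$$
|\tilde\eta|_g^p\le|\eta_R|^p+\tfrac p2|\eta_R|^{p-2}(T_1+T_2)+O(r^{-6}),
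$$
where
$$
T_1=2\langle\eta_R,V\rangle-\langle h\cdot\eta_R,\eta_R\rangle,\qquad
T_2=|V|^2-2\langle h\cdot\eta_R,V\rangle+\tfrac12|h\cdot\eta_R|^2 .
$$

The contribution of $T_1$ vanishes after integration and averaging. For its second term this is Lemma 6. For its first term it follows from $(\ast)$ and the equivariance of $\xi_b$.

On $4\le r\le\delta/\varepsilon$, continuity gives $\eta_R=b_R+o_\delta(1)$. Hence
$$T_2=\tfrac12|u_{b_R}|^2-|v_{b_R}|^2+o_\delta(1)\,r^{-4}+O(r^{-5}).$$
On the two remaining shells, $T_2=O(r^{-4})$ contributes $O(1)$. By (14),
$$
\mathbb E I(\tilde\beta)-\varepsilon^{-4}\le o_\delta(1)\log\tfrac1\varepsilon+O_\delta(1),
$$
$$
\mathbb E I(\tilde\omega)-\varepsilon^{-4}\le\big(o_\delta(1)-c_0\big)\log\tfrac1\varepsilon+O_\delta(1),
\qquad c_0=\tfrac1{12}|\omega(0)|^{4/3}\int_{S^3}|h_0|^2 .
$$
We have $c_0>0$, because a curvature tensor is determined by its sectional curvatures.

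**The pairing.** Let $\xi,\xi'$ be the corrections belonging to $R^*(\beta(0))$ and $R^*(\omega(0))$. They change (8) by
$$\int\chi\xi\wedge\omega_R+\int\chi\xi'\wedge\beta_R+\int\chi\xi\wedge d(\chi\xi').$$
The first two terms are $O(\varepsilon^{-3})$, and they have mean zero by $(\ast)$. The third is $O(\varepsilon^{-1})$. So $\rho_R=1+O(\varepsilon^2)$ and $\mathbb E\rho_R=1+O(\varepsilon^4)$. It follows that $\mathbb E\log\rho_R=O(\varepsilon^4)$.

Now (9) gives
$$
\log\frac{K(M)}{K(S^4)}\ge\big(\tfrac34c_0-o_\delta(1)\big)\,\varepsilon^4\log\tfrac1\varepsilon-O_\delta(\varepsilon^4).
$$
Choose $\delta$ small, and then $\varepsilon$ small. ∎

## 7. Proofs of the main results

**Theorem 1.** In dimension three $W=0$. So Proposition 8 with $\Lambda=1/Y$ gives the strict inequality. Lemma 4 and (4) then give a minimizer and a solution of (1), also in the round case. By [WZ3, Theorem 1.2], the strict inequality also provides a minimizer with the regularity stated in the introduction. ∎

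**Theorem 2.** Suppose that $M$ is not round. If the Weyl tensor is nonzero somewhere, apply Proposition 9. Otherwise (T) holds by assumption, and we apply Proposition 8. In both cases $K(M)>K(S^n)$. Lemma 4 and (4) give an extremal and a solution of (2), also in the round case.

Let $\alpha$ be any nontrivial weak solution of (2) with $\alpha\in L^n$ and $d\alpha\in L^{n/2}$. Testing with closed forms shows that $\alpha$ has least norm among the primitives of $d\alpha$. Testing with $\alpha$ gives $I(d\alpha)=I(\alpha)$. Hence its action satisfies
$$\tfrac2nI(d\alpha)-\tfrac1nI(\alpha)=\tfrac1nI(\alpha)\ge\tfrac1nK(M)^{-n},$$
with equality for the extremal solution.

It remains to treat $\mu^c$. For $n=4$, Jammes [J] proved that $\mu^c=K_2^{-2}$, where $K_2$ is the best constant in
$$\inf_{d\zeta=0}\|\alpha'-\zeta\|_2\le K_2\|d\alpha'\|_{4/3}$$
for 2-forms. By (3) and duality, $K_2=K$.

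For $n=3$, we have $Y=\inf_{\tilde g\in[g]}\lambda_1^+(\tilde g)\operatorname{Vol}(\tilde g)^{1/3}$, where $\lambda_1^+$ is the first positive curl eigenvalue [WZ1, Appendix B]. So $\mu^c$ is the smaller of the values of $Y^2$ for the two orientations, and Theorem 1 applies. ∎

**Proposition 3.** (a) Openness follows by keeping a test form fixed.

For density, take $\beta$ extremal for $Y(S^3)$ and put $F=\varepsilon R\Phi$. The proof of (13) did not use (T). So for every small $\varepsilon$ there is an $R$ with
$$I(F^*\beta)\le1+C\varepsilon^3,\qquad \mathcal H(F^*\beta,F^*\beta)=1/Y(S^3).$$

Choose a smooth trace-free symmetric matrix field $A$, compactly supported in $\mathbb R^3\setminus\{0\}$, with $\int|\beta|^{-1/2}\langle A\cdot\beta,\beta\rangle>0$. Replace $h(y)$ by
$$h(y)+\varepsilon^{5/2}R^{-1}A(\varepsilon Ry)R.$$
By (7), this lowers $I(F^*\beta)$ by $c\,\varepsilon^{5/2}+O(\varepsilon^5)$ with $c>0$. It does not change $\mathcal H$. So the new metric satisfies $Y<Y(S^3)$ for small $\varepsilon$. In the coordinates $z$, the perturbation has amplitude $\varepsilon^{5/2}$ and length scale $\varepsilon$. Its $C^2$ norm is therefore $O(\varepsilon^{1/2})$.

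(b) Since (T) fails, there are smooth closed 1-forms $\gamma_1,\gamma_2$ and a smooth map $\phi:M\to\mathbb R/2\pi\mathbb Z$, representing a primitive class, such that
$$c=\int_M\gamma_1\wedge d\phi\wedge\gamma_2>0.$$
On the associated $N$-fold cyclic cover put $\alpha=\cos(\phi/N)\,\gamma_1+\sin(\phi/N)\,\gamma_2$. Then $\int\alpha\wedge d\alpha=c$ and $\|d\alpha\|_{3/2}^2\le CN^{-2/3}$. So the constant $Y$ of the cover tends to zero as $N\to\infty$. ∎
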